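\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\md}{mod}
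\DeclareMathOperator{\sat}{sat}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Asphericity is exceptional among discriminant complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The smooth fibers in the versal deformation of an isolated hypersurface singularity are parametrized by its discriminant complement. For $x^n$ this is a classifying space for the braid group, and a classical conjecture predicts that it is always aspherical. We show that for plane curves the opposite is the rule. In every topological type of multiplicity at least $16$, or of modality greater than $270$, the discriminant complement of the general member has a higher homotopy group of infinite rank. The aspherical members, if there are any, lie in a subset whose codimension grows linearly with the modality, and infinitely many types have none. In two or more variables, the general germ of multiplicity $d\ge3$ is not aspherical, except possibly when it is simple or simple elliptic.
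\end{abstract}

\maketitle

\section{Introduction}

The space $\Poly_n(\C)$ of monic polynomials of degree $n$ with distinct roots is a $K(\pi,1)$ for the braid group. Up to a contractible factor, it is also the set of smooth fibers in the versal deformation of the singularity $x^n$. Every holomorphic germ $f:(\C^n,0)\to(\C,0)$ with an isolated critical point has such a space, its \emph{discriminant complement} $U_f$. We call $\Pi_f:=\pi_1(U_f)$ the \emph{discriminant group}, and we say that $f$ is \emph{aspherical} if $U_f$ is. Simple singularities are aspherical, by work of Brieskorn and Deligne \cite{Bri70,Del}. The $K(\pi,1)$ conjecture for discriminants predicts the same for every $f$; see \cite[p.~185]{Loo} and the account in \cite{CHQY2}.

We study this conjecture one topological type at a time. The deformations $f_s$ of $f$ with the same Milnor number $\mu$ form the \emph{$\mu$-constant stratum} in the base of a versal deformation. If this stratum has codimension $c(f)$, the \emph{modality} of $f$ is $\md(f)=\mu(f)-c(f)$. The simple singularities are those of modality zero. Say that $f$ is \emph{strongly non-aspherical} if $\pi_i(U_f)\otimes\Q$ is infinite-dimensional for some $i\ge2$. Our main result is that, outside a bounded range of modalities, this is the general behavior in every topological type of plane curve.

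\begin{maintheorem}\label{thm:main}
Let $f$ be an isolated plane curve singularity with $\mu$-constant stratum $S$. Suppose that $f$ has multiplicity at least $16$ or that $\md(f)>270$. Then $f_s$ is strongly non-aspherical for every $s\in S$ outside a closed analytic subset of codimension at least
\[
\max\left\{1,\ \frac{\md(f)}{15}-18\right\}.
\]
\end{maintheorem}

For some topological types the exceptional set is empty.

\begin{maintheorem}\label{thm:all}
For $k\ge5$ and $p\ge1$, every plane curve singularity with the topological type of $y^3+x^ky^2+x^{3k+p}$ is strongly non-aspherical.
\end{maintheorem}

The method is not confined to curves. Let $h$ be a form of degree $d$ in $n$ variables with an isolated critical point. Choose a monomial basis of its Milnor algebra, and put $h_s=h+\sum s_je_j$, where $e_j$ runs over the basis elements of degree at least $d$. Up to isomorphism, these are all the germs of multiplicity $d$ near $h$.

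\begin{maintheorem}\label{thm:dim}
Let $n\ge2$ and $d\ge3$, with $(n,d)\ne(2,3),(2,4),(3,3)$. Then $h_s$ is strongly non-aspherical for every small $s$ outside a proper analytic subset.
\end{maintheorem}

The three excluded pairs give $D_4$, $\widetilde E_7$ and $\widetilde E_6$, which are exactly the cases of modality at most one.

\begin{remark}
The constants in Theorem \ref{thm:main} are not optimal. Allcock \cite{All} deduced the asphericity of all singularities of modality one from a conjecture on Coxeter arrangements, and Example \ref{ex:E18} is a non-aspherical singularity of modality two. Our estimates leave many types of small modality undecided. They also do not apply to the special members of a type, such as $x^d+y^d$.
\end{remark}

\begin{question}
Is the general member of every $\mu$-constant stratum of modality at least two strongly non-aspherical?
\end{question}

\para{Context: spaces of polynomials and strata of differentials}
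Our starting point is Salter's work on the equicritical strata of $\Poly_n(\C)$ \cite{Sal1,Sal2}. That work asks how much of the topology of $\Poly_n(\C)$ is inherited by related spaces of polynomials, and it studies their fundamental groups through monodromy. It is modeled on the conjecture of Kontsevich--Zorich \cite{KZ} that strata of abelian differentials are aspherical. Discriminant complements give an older instance of the same question, and the two overlap: Looijenga--Mondello \cite{LM} describe several strata in genus three by means of simple singularities.

Chen--Huang--Qiu--Yu have recently disproved the Kontsevich--Zorich conjecture \cite{CHQY2}. They also show that the space curve singularities $T_7,W_8,Z_9,Z_{10}$ have non-aspherical discriminant complements. Kn\"orrer \cite{Kno} had found a zero-dimensional complete intersection with this property. None of these singularities is a hypersurface.

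\para{Context: discriminants along the $\mu$-constant stratum}
Pham \cite{Pha} discovered that the topology of the discriminant can change along the $\mu$-constant stratum. In his example, $y^3+x^9$ deforms to a curve with singularities $E_6+E_8$, while the nearby germs of the same topological type do not. Brieskorn \cite{Bri73} asked whether the group $\Pi_f$ is nevertheless constant, and L\"onne \cite{Lon} proved this for plane curves of multiplicity at most three. Our proof exploits the tension between these two phenomena.

\para{Approach}
For general $s\in S$, the space $U_{f_s}$ has the homotopy type of a complex of dimension $c(f)$. We construct a free abelian subgroup of $\Pi_{f_s}$ of larger rank. An obstruction of this kind underlies Hattori's theorem on generic arrangements \cite{Hat}, and Chen--Huang--Qiu--Yu use it together with Zariski's section theorem to treat strata in genus one \cite{CHQY1}.

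Abelian subgroups come from nested degenerations, and we detect them on the homology of cyclic covers. The largest rank detected in this way is the \emph{visible rank} $r(f)$. We show that the visible rank of a semi-quasihomogeneous germ depends only on its weights. The general germ therefore inherits the subgroups produced by special germs such as Pham's, although it does not admit their degenerations. Finally, we deform an arbitrary plane curve singularity into semi-quasihomogeneous pieces and compare the sum of their ranks with Wall's formula for $c(f)$. Each piece contributes a surplus roughly proportional to its modality, while the total loss is at most linear in the multiplicity.

\para{Outline}
Section \ref{sec:rank} introduces the visible rank and the criterion for non-asphericity. Section \ref{sec:sqh} treats semi-quasihomogeneous germs. Section \ref{sec:blocks} estimates the visible rank of $y^m+x^{km}$. The three theorems are proved in Section \ref{sec:proofs}.

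\section{The visible rank}\label{sec:rank}

This section sets up the two sides of our comparison: an upper bound on the dimension of $U_f$, and a way to build abelian subgroups of $\Pi_f$. They are combined in Proposition \ref{prop:criterion}.

\subsection{Versal deformations}
Let $f:(\C^n,0)\to(\C,0)$ have an isolated critical point. Write $\mu(f)=\dim\cO_n/(\partial f)$ and $\tau(f)=\dim\cO_n/(f,\partial f)$. A deformation $F_b$ of $f$, with $b\in(\C^N,0)$, is \emph{versal} if the derivatives $\partial F/\partial b_j|_{b=0}$ span $\cO_n/(f,\partial f)$. Fix a closed Milnor ball $\B\subset\C^n$, and let $b$ range over a sufficiently small open ball, the \emph{base}. The \emph{discriminant} $\Delta$ is the hypersurface of those $b$ for which $X_b=\{F_b=0\}\cap\B$ is singular, and $U_f$ is its complement in the base. We use two standard facts \cite[Chapter 6]{Loo}.

\begin{enumerate}
\item[(V1)] Every deformation of the hypersurface germ $\{f=0\}$ is induced from any versal one. Every versal deformation is the product of one with $\tau(f)$ parameters and a trivial factor. In particular, the homotopy type of $U_f$ depends only on the hypersurface germ.
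\item[(V2)] Suppose that $X_b$ has singularities $g_1,\dots,g_q$. Then near $b$ the base is the product of versal bases for the $g_i$ and a trivial factor, and $\Delta$ is the union of the pullbacks of their discriminants.
\end{enumerate}

By (V2), singularities $g_1,\dots,g_q$ at distinct points of one fiber, which need not be all of its singularities, give a homomorphism
\begin{equation}\label{eq:local}
\Pi_{g_1}\times\dots\times\Pi_{g_q}\longrightarrow\Pi_f,
\end{equation}
defined up to conjugation.

\subsection{Dimension and higher homotopy}
Write $\hd(U)$ for the least dimension of a CW complex homotopy equivalent to $U$.

\begin{lemma}\label{lem:hd}
We have $\hd(U_f)\le\tau(f)$. Moreover, let $S$ be a smooth germ of codimension $c$ in the base, over which the fibers have a single singular point $f_s$. For each $e\ge1$ there is a closed analytic subset $Z\subset S$ of codimension at least $e$ such that $\hd(U_{f_s})\le c+e-1$ for $s\in S\setminus Z$.
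\end{lemma}

\begin{proof}
The complement of a hypersurface in an open ball in $\C^j$ is Stein, so it has $\hd\le j$ by Andreotti--Frankel \cite{AF}. With (V1) this gives the first claim.

Choose a complex analytic Whitney stratification of the base in which $\Delta$ and $S$ are unions of strata. Let $Z$ be the union of the strata in $S$ of codimension at least $e$ in $S$. A point $s\in S\setminus Z$ lies on a stratum of codimension at most $c+e-1$ in the base. By the Thom--Mather theorem \cite[Chapter 1]{Dim}, near $s$ the pair consisting of the base and $\Delta$ is topologically the product of this stratum and a normal slice. The local complement of $\Delta$ at $s$ is $U_{f_s}$, by (V2). It is therefore homotopy equivalent to the complement of a hypersurface in a ball of dimension at most $c+e-1$.
\end{proof}

\begin{lemma}\label{lem:obstruction}
Let $U$ be a connected manifold such that $\pi_1(U)$ contains $A\cong\Z^k$ with $k>\hd(U)$. Then $\pi_i(U)\otimes\Q$ is infinite-dimensional for some $2\le i\le\hd(U)$.
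\end{lemma}

\begin{proof}
Suppose not. By Serre's theorem, the universal cover $\widetilde U$ has finite-dimensional rational homology in degrees up to $\hd(U)$, and it has no homology in higher degrees. Let $q$ be the largest degree with $H_q(\widetilde U;\C)\ne0$. The abelian group $A$ has an eigenvector in this space, say with character $\chi$. Consider the spectral sequence
\[
E^2_{i,j}=H_i\big(A;H_j(\widetilde U;\C)\otimes\chi^{-1}\big)\Longrightarrow H_{i+j}\big(\widetilde U/A;\chi^{-1}\big).
\]
It is supported in $i\le k$ and $j\le q$, so the corner term $E^2_{k,q}$ survives. By Poincar\'e duality for $A$, this term is $(H_q(\widetilde U;\C)\otimes\chi^{-1})^A\ne0$. Hence $k+q\le\hd(U)$, a contradiction.
\end{proof}

\subsection{Cyclic covers}
For $\ell\ge2$ and $b$ in the base, put
\[
M_b=\{(x,z)\in\B\times\C\mid z^\ell=F_b(x)\}.
\]
When $b\in U_f$, this is a Milnor fiber of $f-z^\ell$, so $H^\ell_f:=H_n(M_b;\C)$ has dimension $(\ell-1)\mu(f)$. Let $\rho_\ell$ be the monodromy representation of $\Pi_f$ on $H^\ell_f$. It depends only on the hypersurface germ, because units have $\ell$th roots. Let $\theta$ be the deck transformation $z\mapsto e^{2\pi i/\ell}z$. Since $M_b/\langle\theta\rangle=\B$ is contractible, $\theta$ fixes no nonzero vector in $H^\ell_f$.

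In the situation of \eqref{eq:local}, let $b'\in U_f$ be close to the singular parameter $b$. Then $M_{b'}$ contains disjoint Milnor fibers of the singularities of $M_b$, and collapsing each of them to a point gives $M_b$ up to homotopy. As $H_{n+1}(M_b)=0$, we obtain a $\theta$-equivariant inclusion
\begin{equation}\label{eq:sum}
H^\ell_{g_1}\oplus\dots\oplus H^\ell_{g_q}\subset H^\ell_f.
\end{equation}
An element of $\Pi_{g_i}$ acts by a diffeomorphism supported in the $i$th Milnor fiber. It therefore acts on the $i$th summand by its own monodromy, and trivially on the other summands and on the quotient by their sum.

\begin{definition}[Visible rank]
A homomorphism $\alpha:\Z^k\to\Pi_f$ is \emph{visible} if for each $v\ne0$ there is an $\ell$ such that $\rho_\ell(\alpha(v))$ has an eigenvalue different from $1$. The \emph{visible rank} $r(f)$ is the supremum of the $k$ for which a visible homomorphism exists. For a smooth germ we put $r=0$.
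\end{definition}

Visible homomorphisms are injective, so Lemmas \ref{lem:hd} and \ref{lem:obstruction} give our criterion.

\begin{proposition}\label{prop:criterion}
If $r(f)>\tau(f)$, then $f$ is strongly non-aspherical. If $S$ is as in Lemma \ref{lem:hd} and $r(f_s)\ge c+e$ for all $s\in S$, where $e\ge1$ is an integer, then $f_s$ is strongly non-aspherical for $s$ outside a closed analytic subset of $S$ of codimension at least $e$.
\end{proposition}

\subsection{Building visible subgroups}
Give the variables positive integer weights $w_1,\dots,w_n$. A \emph{quasihomogeneous singularity} is a weighted homogeneous polynomial $h$, say of degree $D$, with an isolated critical point at the origin. For a polynomial $G$ and $t>0$, write
\[
G^t(x)=t^D\,G(t^{-w_1}x_1,\dots,t^{-w_n}x_n).
\]
This operation multiplies a monomial of weighted degree $j$ by $t^{D-j}$.

\begin{lemma}\label{lem:add}
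\leavevmode
\begin{enumerate}
\item If $g_1,\dots,g_q$ occur at distinct points of a fiber of a sufficiently small deformation of $f$, then $r(f)\ge\sum r(g_i)$.
\item Let $h$ be a quasihomogeneous singularity of degree $D$, and let $G-h$ be a polynomial of weighted degree less than $D$. If $g_1,\dots,g_q$ occur at distinct points of $\{G=0\}$ and $\sum\mu(g_i)<\mu(h)$, then $r(h)\ge1+\sum r(g_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take visible homomorphisms to the $\Pi_{g_i}$ and compose their product with \eqref{eq:local}. By \eqref{eq:sum}, the resulting homomorphism $\alpha$ is visible.

For (2), note that $G^t\to h$ as $t\to0$, and that the singular points of $\{G^t=0\}$ tend to the origin. So we again have a visible $\alpha$. Use the versal deformation $h+\sum b_je_j$, where the $e_j$ are a monomial basis of the Milnor algebra. The circle acts on $U_h$ by $b_j\mapsto e^{i(D-\deg e_j)\phi}b_j$, and its orbits define a central element $\zeta\in\Pi_h$. The maps
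\[
(x_1,\dots,x_n,z)\longmapsto(e^{iw_1\phi}x_1,\dots,e^{iw_n\phi}x_n,e^{iD\phi/\ell}z),\qquad 0\le\phi\le2\pi,
\]
transport $M_b$ along an orbit. Thus $\rho_\ell(\zeta)=\theta^D$.

We claim that $(a,v)\mapsto\zeta^a\alpha(v)$ is visible. The case $a=0$ is (1). If $a\ne0$, choose a prime $\ell$ not dividing $aD$. Then $\theta^{aD}$ generates the deck group, so $1$ is not among its eigenvalues. The quotient of $H^\ell_h$ by $\bigoplus H^\ell_{g_i}$ is nonzero by hypothesis, and $\zeta^a\alpha(v)$ acts on it as $\theta^{aD}$.
\end{proof}

\begin{lemma}\label{lem:simple}
If $g$ is a simple singularity, in any number of variables, then $r(g)\ge\mu(g)$.
\end{lemma}

\begin{proof}
A simple singularity is quasihomogeneous, and it has a versal deformation by terms of lower degree. Each of $A_k,D_k,E_k$ deforms to $A_{k-1}$, where $A_0$ denotes a smooth point. Apply Lemma \ref{lem:add}(2) and induct on $k$.
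\end{proof}

\section{Semi-quasihomogeneous singularities}\label{sec:sqh}

A germ is \emph{semi-quasihomogeneous} if it is the sum of a quasihomogeneous singularity, its \emph{principal part}, and terms of higher weighted degree. The aim of this section is the following result, which transfers abelian subgroups from special germs to general ones.

\begin{proposition}\label{prop:weights}
Fix weights $w_1,\dots,w_n$ and a degree $D$ with $2w_i<D$ for all $i$. Then all semi-quasihomogeneous germs with these weights and this degree have the same visible rank.
\end{proposition}

\subsection{The lower-degree slice}
Let $\cP$ be the space of polynomials of weighted degree at most $K$, with the norm for which the monomials are orthonormal. We take $K$ so large that $\cP$ spans the Milnor algebra of each germ in question, and that each such germ is isomorphic to its truncation in $\cP$ \cite[\S12]{AGV}. All these germs have the same Milnor number $\mu$.

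Let $P\subset\cP$ be the subspace of polynomials of weighted degree less than $D$. It is closed under differentiation. By the hypothesis on the weights, it contains every polynomial of ordinary degree at most two.

Fix a quasihomogeneous singularity $h$ of degree $D$. A small ball $\cN\subset\cP$ about $h$ is the base of a versal deformation of $h$, with fiber $\{F=0\}$ over $F$. Each $F\in\cN$ has exactly $\mu$ critical points $p_j$ in $\B$, counted with multiplicity. Put
\[
\chi_F(t)=\prod_{j=1}^\mu\big(t-F(p_j)\big).
\]
Let $\Lambda\subset\cP$ and $P'\subset P$ be the subspaces of polynomials without constant term, and let $\Lambda'=h+P'$. Near $h$, the discriminant is the set of $F-t$ with $F\in\Lambda$ and $\chi_F(t)=0$. Let $\Sigma\subset\Lambda\cap\cN$ be the set where $\chi_F$ has a multiple root.

\begin{lemma}\label{lem:transverse}
Every irreducible component $E$ of $\Sigma\cap\Lambda'$ has codimension one in $\Lambda'$. At a general point of $E$, the set $\Sigma$ is a smooth hypersurface transverse to $\Lambda'$.
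\end{lemma}

\begin{proof}
Since $\Sigma$ is defined by one equation, $E$ has codimension at most one. Let $F$ be a general point of $E$, and let $T\subset P'$ be the tangent space to $E$ there. Along $E$ near $F$, the critical points move holomorphically. Their Milnor numbers, their coranks, and the coincidences among their values are constant.

Let $F_u$ be a path in $E$ through $F$ with derivative $e\in T$, and let $p(u)$ be a critical point of $F_u$. Differentiating $dF_u(p(u))=0$ shows that $de(p)$ vanishes on the kernel of $\Hess_pF$. As $P'$ contains the linear forms and $T$ has codimension at most one, this kernel has dimension at most one. So each critical point is of some type $A_k$. By the splitting lemma with parameters, there are local coordinates depending holomorphically on $u$ in which
\[
F_u=v(u)+x_1^{k+1}+x_2^2+\dots+x_n^2.
\]
Differentiating in $u$ shows that $e$ is congruent to the constant $\dot v$ modulo the Jacobian ideal of $F$ at $p$.

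For a critical value $v$ of $F$, let $Z_v$ be the union of the components of the critical scheme of $F$ in $\B$ whose underlying points have value $v$. We have shown that $T$ lies in the kernel of the restriction map
\[
\lambda:P\longrightarrow\bigoplus_v\cO(Z_v)/\C.
\]
The constants lie in this kernel too, so $\lambda$ has rank at most the codimension of $E$. Since $F\in\Sigma$, some $Z_v$ has length at least two, and then $\lambda$ is nonzero on linear forms. Thus $E$ has codimension one and $\lambda$ has rank one.

Polynomials of degree at most two surject onto the coordinate ring of any subscheme of $\C^n$ of length three. Hence no $Z_v$ has length three or more. Suppose that two of these schemes, $Z$ and $Z'$, have length two. Let $L$ and $L'$ be the affine lines that they span. We show that $\lambda$ then has rank at least two.

If $L\ne L'$, choose an affine function $a$ that vanishes on $L$ but not on all of $L'$. Either $a$ is nonconstant on $Z'$, or it is a nonzero constant there and $aa'$ is nonconstant on $Z'$ for some affine function $a'$. In both cases, an element of $P$ vanishes on $Z$ and is nonconstant on $Z'$. Together with a linear form that is nonconstant on $Z$, this gives rank at least two.

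If $L=L'$, some partial derivative $\partial_iF$ does not vanish identically on $L$, because the critical points are isolated. It vanishes on the scheme $Z\sqcup Z'$ of length four, so its restriction to $L$ has degree at least four. Now $\partial_iF$ lies in $P$, and so do its iterated derivatives along $L$. Hence $P$ surjects onto $\cO(Z\sqcup Z')$, and again the rank is at least two.

We conclude that exactly one $Z_v$ has length two and that the others have length one. So $Z_v$ consists either of two Morse points or of one point of type $A_2$. In the first case, $\Sigma$ is defined near $F$ in $\Lambda$ by the difference of two critical values. In the second, it is defined by the coefficient $a$ in the local normal form $x_1^3+ax_1+x_2^2+\dots+x_n^2+\mathrm{const}$. In both cases, the differential of this equation is a nonzero multiple of the restriction map $\Lambda\to\cO(Z_v)/\C\cong\C$, which is nonzero on $P'$.
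\end{proof}

\subsection{The fundamental group of the slice}
We use the Zariski--van Kampen theorem in the following form; compare \cite[Chapter 4]{Dim}. Let $T$ be a polydisk and $\D$ a disk. Let $\chi$ be a monic polynomial with coefficients holomorphic on $T$, whose roots stay in a compact subset of $\D$. Suppose that $\chi$ has multiple roots precisely over a proper subset $\Sigma_\chi\subset T$. Then $\pi_1((\D\times T)\setminus\{\chi=0\})$ is the quotient of the fundamental group of any fiber over $T\setminus\Sigma_\chi$ by the relations $x=\beta(x)$, where $\beta\in\pi_1(T\setminus\Sigma_\chi)$ acts by braid monodromy.

Let $W_h$ be the complement of $\Delta$ in a small ball about $h$ in $h+P$.

\begin{lemma}\label{lem:slice}
The inclusion induces an isomorphism $\pi_1(W_h)\to\Pi_h$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a reduced equation for $\Sigma$ at $h$. By Lemma \ref{lem:transverse}, its restriction to $\Lambda'$ is nonzero and reduced. Choose affine coordinates on $\Lambda$, centered at $h$, such that $\Lambda'$ is a coordinate subspace containing the first axis and $\sigma$ does not vanish identically on that axis. By the preparation theorem, there are arbitrarily small polydisks $T$ about $h$ on which $\Sigma$ is defined by a Weierstrass polynomial in the first coordinate, whose roots stay in a compact subdisk.

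Put $T'=T\cap\Lambda'$. As $\sigma|_{\Lambda'}$ is reduced, the Weierstrass polynomial has distinct roots on some disk in $T'$ parallel to the first axis. By Zariski--van Kampen, the loops in this disk generate $\pi_1(T\setminus\Sigma)$. Hence
\[
\pi_1(T'\setminus\Sigma)\longrightarrow\pi_1(T\setminus\Sigma)
\]
is surjective.

Now apply Zariski--van Kampen to $\chi_F(t)$ on $\D\times T$ and on $\D\times T'$, with $T$ small relative to $\D$. The two fundamental groups are quotients of the same free group by the same relations. So $(\D\times T')\setminus\Delta\to(\D\times T)\setminus\Delta$ is an isomorphism on $\pi_1$. The sets $\D\times T$ form a neighborhood basis of $h$ in $\cP$, so the local fundamental groups agree as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weights}]
We first show that $r(f)=r(h)$ for every semi-quasihomogeneous $f\in\cP$ of degree $D$ that is close enough to $h$. Let $j:\Pi_f\to\Pi_h$ be the homomorphism \eqref{eq:local}. As $\mu(f)=\mu(h)$, the inclusions \eqref{eq:sum} are equalities. Thus a homomorphism $\alpha$ to $\Pi_f$ is visible if and only if $j\alpha$ is. It therefore suffices to show that $j$ has a right inverse.

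Take the ball defining $W_h$ to have less than half the radius of $\cN$. Let $h+Y$ be a compact deformation retract of $W_h$, with $Y\subset P$. By compactness, there is $\delta>0$, less than half the radius of $\cN$, such that
\begin{equation}\label{eq:compact}
f'+g\in\cN\setminus\Delta\qquad\text{whenever }\|f'-h\|<\delta\text{ and }g\in Y.
\end{equation}
Suppose that $\|f-h\|<\delta$. We claim that $f+g^t\in\cN\setminus\Delta$ for all $g\in Y$ and $0<t\le1$.

This polynomial lies in $\cN$ because $\|g^t\|\le\|g\|$. All terms of $f$ have degree at least $D$, so $\|f^{1/t}-h\|\le\|f-h\|$. By \eqref{eq:compact}, $f^{1/t}+g$ has $\mu$ critical points in $\B$, none with value zero. Since $f+g^t=(f^{1/t}+g)^t$, and the substitution $x_i\mapsto t^{w_i}x_i$ maps $\B$ into itself, $f+g^t$ also has $\mu$ critical points in $\B$ with nonzero values. It has no other critical points in $\B$, and the claim follows.

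For small $t$, the map $g\mapsto f+g^t$ sends $Y$ into an arbitrarily small ball about $f$. It therefore induces $\pi_1(Y)\to\Pi_f$. By the claim and \eqref{eq:compact}, this map is homotopic in $\cN\setminus\Delta$ to $g\mapsto f+g$, and then to $g\mapsto h+g$. So its composite with $j$ is the isomorphism of Lemma \ref{lem:slice}, up to conjugation. This gives the right inverse.

Finally, let $f\in\cP$ be any semi-quasihomogeneous polynomial with principal part $h$. The germs $f^{1/t}$ are isomorphic to $f$ and tend to $h$ as $t\to0$, so $r(f)=r(h)$. We have also shown that $r$ is locally constant on the set of principal parts. That set is Zariski open in a vector space, hence connected.
\end{proof}

\section{The visible rank of \texorpdfstring{$y^m+x^{km}$}{the model singularities}}\label{sec:blocks}

The singularities $y^m+x^{km}$ are the models for the pieces into which we will break an arbitrary plane curve singularity. Here we bound their visible ranks from below, using curves with many singular points. Put
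\[
R(m,a)=r(y^m+x^a)+1,\qquad \gamma(m)=\binom{m+1}2-1.
\]
The $\mu$-constant stratum of $y^m+x^{km}$ has codimension $k\gamma(m)-1$, so we are interested in the amount by which $R(m,km)$ exceeds $k\gamma(m)$. Define
\[
\eps_m=\begin{cases}0&2\le m\le4,\\ 1&5\le m\le7,\\ (j-1)(j-3)&m\ge8,\ j=\lfloor m/2\rfloor,\end{cases}
\qquad
E(m,k)=\begin{cases}0&m=2,\\ \lfloor 2k/5\rfloor&m=3,\\ \max\{0,k-2\}&m=4,\\ k\eps_m&m\ge5.\end{cases}
\]

\begin{proposition}\label{prop:blocks}
For $m\ge2$ and $k\ge1$, we have $R(m,km)\ge k\gamma(m)+E(m,k)$.
\end{proposition}

\subsection{Ordinary multiple points}
By Proposition \ref{prop:weights}, all ordinary $m$-fold points with $m\ge3$ have visible rank $R(m,m)-1$. A reduced projective plane curve of degree $m$ has a transverse line, which we may take as the line at infinity. Lemma \ref{lem:add}(2) then applies to the affine equation of the curve.

\begin{lemma}\label{lem:ordinary}
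For $m\ge2$, we have $R(m,m)\ge\gamma(m)+\eps_m$.
\end{lemma}

\begin{proof}
The curve $(x-1)(y^m+x^m)=0$ has an ordinary $m$-fold point and $m$ nodes. Their total Milnor number is $(m-1)^2+m<m^2$, so
\[
R(m+1,m+1)\ge R(m,m)+m+1.
\]
As $\gamma(m+1)=\gamma(m)+m+1$, the difference $R(m,m)-\gamma(m)$ is nondecreasing. It is nonnegative for $m=2$ by Lemma \ref{lem:simple}. It remains to treat $m=5$ and even $m\ge8$.

The quintic $xy(x^3+yz^2)=0$ has a point of type $D_8$ at $[0:0:1]$ and a point of type $D_5$ at $[0:1:0]$. Since $8+5<16$, we get $R(5,5)\ge15=\gamma(5)+1$.

For $m=2j$ we use a Kummer cover, in the manner of Hirano \cite{Hir}. The curve
\[
x^{2j}+y^{2j}+z^{2j}-2(x^jy^j+y^jz^j+z^jx^j)=0
\]
is the preimage of a smooth conic under the $j$th power map, so it is reduced. In the chart $z=1$ its equation is $(y^j-1)^2=x^j(2y^j+2-x^j)$, which exhibits $j$ points of type $A_{j-1}$ on the line $x=0$. By symmetry there are $3j$ such points. Since $3j(j-1)<(2j-1)^2$, we get
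\[
R(2j,2j)\ge3j(j-1)+2=\gamma(2j)+(j-1)(j-3).\qedhere
\]
\end{proof}

\subsection{Higher contact}

\begin{proof}[Proof of Proposition \ref{prop:blocks}]
Lemma \ref{lem:add}(2), applied to $y^m+x^a(x-1)^b$, gives
\begin{equation}\label{eq:super}
R(m,a+b)\ge R(m,a)+R(m,b)\qquad(a,b\ge1).
\end{equation}
With Lemma \ref{lem:ordinary}, this yields $R(m,km)\ge k\gamma(m)+k\eps_m$. This settles every case except $m=3$ and $m=4$, and it settles $m=4$ when $k\le2$.

For $1\le a\le5$, the germ $y^3+x^a$ is smooth or simple, with Milnor number $2a-2$. So $R(3,a)\ge2a-1$ in this range. By \eqref{eq:super}, for every $a\ge1$,
\begin{equation}\label{eq:trigonal}
R(3,a)\ge2a-\lceil a/5\rceil.
\end{equation}
In particular $R(3,3k)\ge5k+\lfloor2k/5\rfloor$, which is the claim for $m=3$.

For $m=4$, consider the union of the four graphs $y=\pm x^k\pm2(x-1)^k$. With $x$ of weight $1$ and $y$ of weight $k$, its equation has top part $(y^2-x^{2k})(y^2-9x^{2k})$, of Milnor number $12k-3$. The curve has two points of type $A_{2k-1}$ over $x=0$, two more over $x=1$, and $2k$ nodes on the line $y=0$. Their total Milnor number is $10k-4$. By Lemma \ref{lem:add}(2) and Proposition \ref{prop:weights},
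\[
R(4,4k)\ge10k-2=k\gamma(4)+k-2.\qedhere
\]
\end{proof}

\begin{example}\label{ex:E18}
The germ $f=y^3+x^7y+x^{10}$ has type $E_{18}$ and modality two. Its principal part $y^3+x^{10}$ deforms to $y^3+x^5(x-1)^5$, which has two points of type $E_8$. Hence $r(f)\ge17$ by Proposition \ref{prop:weights}. On the other hand, the Milnor algebra of $f$ has basis $x^iy^j$ with $i\le8$ and $j\le1$, and
\[
3xf_x+10yf_y-30f=x^7y.
\]
So $x^7y$ and $x^8y$ lie in $(f,\partial f)$, and $\tau(f)\le16$. Thus $f$ is strongly non-aspherical.
\end{example}

\section{Proofs of the main theorems}\label{sec:proofs}

We now pass from the models of Section \ref{sec:blocks} to arbitrary plane curve singularities. In Section \ref{ss:chains} we bound $r(f)$ in terms of the infinitely near points of $f$, and in Section \ref{ss:main} we compare this bound with $c(f)$. The last two subsections prove Theorems \ref{thm:all} and \ref{thm:dim}.

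\subsection{Chains of infinitely near points}\label{ss:chains}
Let $f$ be an isolated plane curve singularity of multiplicity $m\ge2$. For each infinitely near point $q$ on the curve, including the origin, let $m_q$ be the multiplicity of the strict transform at $q$. A \emph{chain} is a maximal sequence of consecutive infinitely near points that all have the same multiplicity, this multiplicity being at least two. The chains partition the points with $m_q\ge2$. Write $m_C$ for the multiplicity of a chain $C$ and $k_C$ for its number of points.

The deformation in the next proof is a weighted form of the construction of A'Campo \cite{ACa} and Gusein-Zade, in which the strict transform is moved off the exceptional curve.

\begin{lemma}\label{lem:chains}
The number $N$ of chains is at most $m-1$, and
\[
r(f)\ge\sum_C\big(R(m_C,k_Cm_C)-1\big).
\]
\end{lemma}

\begin{proof}
We induct on $m$. After a change of coordinates and multiplication by a unit,
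\[
f=y^m+\sum_{i=2}^ma_i(x)y^{m-i},\qquad \operatorname{ord}a_i\ge i.
\]
Let $k$ be maximal such that $b_i=x^{-ki}a_i$ is holomorphic for every $i$, and put $\tilde f=y^m+\sum b_i(x)y^{m-i}$. This is the strict transform after $k$ blow-ups at points of multiplicity $m$.

Let $g_1,\dots,g_q$ be the singularities of $\tilde f$ on the line $x=0$, with multiplicities $m_1,\dots,m_q$. Then $\sum m_j\le m$. Moreover each $m_j$ is less than $m$. Indeed, since $\tilde f$ has no $y^{m-1}$ term, a point of multiplicity $m$ would have to be the origin, and this would contradict the maximality of $k$. So the first chain of $f$ has $k$ points, and the remaining chains are those of the $g_j$. By induction,
\[
N\le1+\sum_j(m_j-1)\le m-1.
\]

Now deform $f=F_0$ by
\[
F_t(x,y)=y^m+\sum_{i=2}^mx^{ki}\,b_i(x-t)\,y^{m-i}=x^{km}\,\tilde f\big(x-t,\,y/x^k\big).
\]
Let $t\ne0$ be small. The curve $F_t=0$ has the singularities $g_1,\dots,g_q$ on the line $x=t$. Since $f$ is reduced, the polynomial $\tilde f(-t,y)$ has distinct roots. So at the origin $F_t$ is semi-quasihomogeneous, with weights $(1,k)$ and degree $km$. Its visible rank there is $R(m,km)-1$. This follows from Proposition \ref{prop:weights} if $m\ge3$, and if $m=2$ the germ is isomorphic to $y^2+x^{2k}$. Lemma \ref{lem:add}(1) and the inductive hypothesis complete the proof.
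\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:main}
The $\mu$-constant stratum $S$ of a plane curve singularity consists of germs of one topological type, and it is smooth \cite{Wah}. Its codimension is given by a formula of Wall \cite{Wal}; see also \cite[\S II.2]{GLS}:
\begin{equation}\label{eq:wall}
c(f)=\sum_Ck_C\,\gamma(m_C)+\sat(f)-1.
\end{equation}
Here $\sat(f)$ is the number of \emph{satellite points} of the curve, that is, of infinitely near points on it that lie on two exceptional curves. By the proximity equalities, the multiplicities of a branch at its satellite points add up to one less than the multiplicity of the branch. Hence $\sat(f)\le m-1$.

If $f$ has $b$ branches, then $\mu(f)=\sum_qm_q(m_q-1)-b+1$ by Milnor's formula. Also $b+\sat(f)\ge2$, because $f$ is singular. Subtracting \eqref{eq:wall}, we find
\begin{equation}\label{eq:mod}
\md(f)=\sum_Ck_C\binom{m_C-1}2-b-\sat(f)+2\le\sum_Ck_C\binom{m_C-1}2.
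\end{equation}

Lemma \ref{lem:chains}, Proposition \ref{prop:blocks} and \eqref{eq:wall} give, for every $s\in S$,
\begin{equation}\label{eq:surplus}
r(f_s)-c(f)\ge\sum_CE(m_C,k_C)-N-\sat(f)+1\ge\sum_CE(m_C,k_C)-2m+3.
\end{equation}
Denote the integer on the right by $e$. By Proposition \ref{prop:criterion}, it suffices to show that $e\ge1$ when $m\ge16$, and that $e\ge\md(f)/15-18$ in all cases. Put $j=\lfloor m/2\rfloor$, so that $m\le2j+1$.

If $m\ge16$, then $j\ge8$, and the first chain alone gives
\[
e\ge\eps_m-2m+3\ge j^2-8j+4>0.
\]

For the second inequality, put $\delta_m=\eps_m-\frac1{15}\binom{m-1}2$ for $m\ge5$, and $\delta_m=0$ for $m\le4$. Then $\delta_m\ge0$. For $m\le7$ this holds because $\binom62=15$. For $m\ge8$ it holds because
\[
\binom{m-1}2\le j(2j-1)\le15(j-1)(j-3).
\]
It follows from the definition of $E$ that
\[
E(m',k)\ge\frac k{15}\binom{m'-1}2+\delta_{m'}-\frac25\qquad\text{for all }m'\ge2,\ k\ge1,
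\]
where the term $\frac25$ is needed only for $m'=3,4$. Sum this over the at most $m-1$ chains, keeping the term $\delta$ only for the first chain. By \eqref{eq:mod},
\[
e\ge\frac{\md(f)}{15}-\left(\frac{12}5(m-1)-1-\delta_m\right).
\]
For $m\le7$ the expression in parentheses is less than $14$. For $m\ge8$ it is at most
\[
\frac{24j}5-1-(j-1)(j-3)+\frac{j(2j-1)}{15}=18-\frac{(j-5)(13j-66)}{15},
\]
which is at most $18$ for every integer $j$. \qed

\subsection{Proof of Theorem \ref{thm:all}}
Let $f=y^3+x^ky^2+x^{3k+p}$. We first recall why every germ of this topological type, which is Arnold's $J_{k,p}$, defines a curve isomorphic to $\{f=0\}$. Write such a germ in the form used for Lemma \ref{lem:chains}:
\[
y^3+u(x)x^{2k}y+v(x)x^{3k}.
\]
The cubic $y^3+u(0)y+v(0)$ has a double root and a simple root, so $u$ and $v$ are units. Rescaling $y$ by $v/u$ and dividing by a unit gives $y^3+\lambda(x)(x^{2k}y+x^{3k})$, where $\lambda=u^3/v^2$. The discriminant of this cubic in $y$ has order $\mu+2=6k+p$ in $x$, so $4\lambda+27$ has order $p$. Choose the coordinate $x$ so that $4\lambda+27=x^p$, and rescale $y$ again to restore the form of the equation. The result depends only on $k$ and $p$.

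It now suffices to show that $r(f)>\tau(f)$. For small $t\ne0$, the curve
\[
y^3+x^ky^2+x^{3k}(x-t)^p=0
\]
has a point of type $A_{p-1}$ at $(t,0)$. At the origin it is semi-quasihomogeneous, with weights $(1,k)$ and degree $3k$. By Lemma \ref{lem:add}(1), Proposition \ref{prop:weights} and \eqref{eq:trigonal},
\[
r(f)\ge5k+\lfloor2k/5\rfloor-1+(p-1)\ge5k+p\qquad(k\ge5).
\]

The polynomials $f$, $xf_x$ and $yf_y$ are linear combinations of the three monomials of $f$, with determinant $p\ne0$. So these monomials lie in $(f,\partial f)$. Modulo this ideal, $f_y$ expresses $y^2$ as a multiple of $x^ky$, and then $f_x$ expresses $x^{2k-1}y$ as a multiple of $x^{3k+p-1}$. The quotient is therefore spanned by the $x^i$ with $i<3k+p$ and the $x^iy$ with $i<2k-1$. Thus $\tau(f)\le5k+p-1$. \qed

\subsection{Proof of Theorem \ref{thm:dim}}
The germs $h_s$ form a linear subspace in the base of the versal deformation of $h$. Its codimension is the dimension of the Milnor algebra in degrees less than $d$, namely
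\[
c(n,d)=\binom{n+d-1}n-n.
\]
By Proposition \ref{prop:weights}, the visible rank of $h_s$ is a number $r(n,d)$ that depends only on $n$ and $d$. By Proposition \ref{prop:criterion}, we need only show that $r(n,d)>c(n,d)$. For $n=2$ and $d\ge5$ this is Lemma \ref{lem:ordinary}, since $c(2,d)=\gamma(d)-1$.

For $n\ge3$ we add polynomials in separate variables, as in Chmutov's construction of nodal hypersurfaces. All the polynomials below have degree $d$, and their leading forms have isolated critical points. Suppose that $\{G=0\}$ has simple singularities of total Milnor number $T$, and that $\{G'=0\}$ has $\nu$ nodes. Then $\{G+G'=0\}$ has simple singularities of total Milnor number $\nu T$. We can take $\nu=\lfloor d/2\rfloor$ in one variable, and $\nu=\binom d2$ in two variables by using $d$ general lines. In each case $\nu$ is less than the Milnor number of the leading form of $G'$, so the strict inequality required in Lemma \ref{lem:add}(2) holds for $G+G'$. By that lemma and Lemma \ref{lem:simple}, it is enough to reach a total Milnor number $T_n\ge c(n,d)$ in $n$ variables.

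For $d\ge4$, start with $x^d$, add $d$ lines, and then add one variable at a time. This gives
\[
T_n=(d-1)\binom d2\lfloor d/2\rfloor^{\,n-3}.
\]
For $(n,d)=(3,4)$ we have $T_3=18$ and $c(3,4)=17$. The stronger inequality $T_n\ge\binom{n+d-1}n$ holds for $(n,d)=(4,4)$, where it reads $36\ge35$. It also holds for $n=3$ and $d\ge5$, where it reads $3(d-1)^2\ge(d+1)(d+2)$. It persists as $n$ increases, because $(n+d)/(n+1)\le\lfloor d/2\rfloor$ for $n\ge3$ and $d\ge4$.

For $d=3$, start with $x^3+y^3$ or with $x^3$, and repeatedly add three lines. This gives $T_4=12$, $T_5=18$ and $T_{n+2}=3T_n$. On the other side, $c(n,3)=(n^2+n+2)/2$, so $c(4,3)=11$, $c(5,3)=16$, and $c(n+2,3)\le3c(n,3)$ for $n\ge4$. Hence $T_n\ge c(n,3)$ for all $n\ge4$. \qed

\end{document}
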